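\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\refstepcounter{section}\begin{center}{\bf \thesection.\ #1}\end{center}}
\newcommand{\subsect}[1]{\begin{center}{\em #1}\end{center}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Ex}{{\rm Ex}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Weight filtrations for degenerating nonabelian Hodge structures}

\sect{Introduction}

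When a smooth projective variety $X_t$ degenerates, its cohomology stays the same while the Hodge metric moves. By Schmid's theorem \cite{Schmid} the squared norm of a fixed class grows like an integer power of $\log(1/|t|)$, and the integer is read off from the weight filtration of the monodromy. In nonabelian Hodge theory the fixed object is a local system $V$, that is, a point of the Betti moduli space $M_B$. What moves is the harmonic metric $h_t$ of $V$ \cite{Corlette}, and with it Hitchin's hyperk\"ahler metric \cite{Hitchin} on the tangent space $H^1(X_t,\End V)$.

The last section of Simpson's paper \cite{Simpson} poses the problem of describing this degeneration. It asks in particular for estimates of Schmid's type, and suggests studying the resulting family of quaternionic structures on the fixed variety $M_B$. The first difficulty is to find the weight filtration. The monodromy usually moves the point $V$, so it provides no nilpotent operator on the tangent space.

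We construct this weight filtration and prove the corresponding norm estimates, for every irreducible local system and every one-parameter projective degeneration. Let $t\to0$ along a ray and put $T=\frac1{2\pi}\log(1/|t|)$. Then each nonzero tangent vector $c$ at $V$ satisfies
$$
\|c\|_t^2=T^{\,w(c)+o(1)},\qquad w(c)\in\qq .
$$
The essential case is that of curves acquiring nodes. There we also determine the growth of $h_t$ itself, and we expand its energy, which up to a constant factor is the K\"ahler potential of Hitchin's metric:
$$
\Ee(h_t)=aT+\Ee_0+\big(Q_{\min}+o(1)\big)\frac{(\log T)^2}{T}.
$$
The weights and the rational number $Q_{\min}$ are obtained from $V$ and the vanishing cycles by linear algebra. They do not depend on the complex structure of the limit curve, and they are unchanged when an automorphism of $\cc$ is applied to the coefficients of $V$. Unlike Schmid's weights they need not be integers: all denominators occur.

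\begin{center}$\ast\qquad\qquad\ast\qquad\qquad\ast$\end{center}

Some cases have long been understood. For unitary $V$ the metric $h_t$ is constant. If $V$ extends to a variation of Hodge structure on the total space of the smooth fibers, the estimates for $h_t$ are those of Cattani, Kaplan and Schmid \cite{CKS}, which Mochizuki \cite{Mochizuki} extended to tame harmonic bundles. Wolf \cite{Wolf} studied harmonic maps between hyperbolic surfaces when the source acquires nodes. Swoboda \cite{Swoboda} proved a gluing theorem for rank two solutions of Hitchin's equations with logarithmic poles. For harmonic maps to compact targets, Chen and Tian \cite{ChenTian} studied the convergence of long necks to geodesics.

Here we make no assumption on the monodromy around the vanishing cycles, nor on the restrictions of $V$ to the components. These restrictions may fail to be semisimple, and then the metric degenerates on the whole component. The filtrations which describe this satisfy two conditions, each known from another context. One is the existence of relative monodromy filtrations, as in Deligne \cite{Deligne} and Steenbrink and Zucker \cite{SZ}. The other is the semisimplicity of all subquotients of width less than one. It was introduced by Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP}, who showed that the filtration of least norm with this property governs gradient flows on quiver representations. Our functional $Q$ is in the same spirit as their norm. It can have many minima, so a second, lexicographic, minimization is needed. This resembles the max-balancing of graphs in \cite{SS}.

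\begin{center}$\ast\qquad\qquad\ast\qquad\qquad\ast$\end{center}

After some linear algebra in \S2, we define the weight filtration and state the main theorem in \S3. The energy is computed in \S4. In \S5 we compare Hodge norms with norms on a finite complex, and in \S6 we use this to carry out the second minimization. The consequences for the quaternionic structure in any dimension and for the nonabelian Noether-Lefschetz locus are in \S7.

This settles the orders of growth in Simpson's problem, but not all of that problem. We obtain neither complete asymptotic expansions nor a Clemens-Schmid sequence; see \S8.

\sect{Filtrations as limits of metrics}

Two hermitian metrics on a complex vector space are related by $h'=he^u$ with $u$ self-adjoint for $h$. Put $d(h,h')=({\rm Tr}\,u^2)^{1/2}$. The space of metrics has nonpositive curvature. Thus the distance between two geodesics is a convex function, and for a geodesic $p_\tau$, $0\le\tau\le1$, we have
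\begin{equation}\label{cat}
d(q,p_\tau)^2\le(1-\tau)d(q,p_0)^2+\tau d(q,p_1)^2-\tau(1-\tau)d(p_0,p_1)^2 .
\end{equation}
Along a geodesic some basis stays orthogonal and the logarithms of its norms are affine. Hence $\log|x|$ is convex for any fixed tensor $x$.

Our filtrations are increasing and indexed by $\rr$. The {\em weight} $w(x)$ of $x\ne0$ is the least $a$ with $x\in W_a$. Filtrations pass to subquotients and tensor constructions; a linear map has weight $\le c$ when it sends each $W_a$ into $W_{a+c}$. Two filtrations $W,W'$ have a common adapted basis $x_i$, and we put
$$
d(W,W')^2=\sum\big(w(x_i)-w'(x_i)\big)^2 .
$$
Fix a background metric $h^\circ$. Let $Y_W$ be the self-adjoint operator whose eigenspaces and eigenvalues split $W$, and put $T^W:=h^\circ T^{Y_W}$ for $T\ge1$. Up to bounded distance this is the metric with $|x_i|^2=T^{w(x_i)}$, diagonal in any chosen adapted basis. So $d(T^W,T^{W'})=d(W,W')\log T+O(1)$, and (\ref{cat}) holds for filtrations too.

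Let $\sigma\to\infty$. A sequence of metrics $h=h^\circ e^u$ has {\em limit $W$ at scale $\sigma$} if $u/\sigma\to Y_W$. Such limits pass to direct sums and tensor constructions. They are weak: a limit $W$ at scale $\log T$ need not satisfy $d(h,T^W)=o(\log T)$.

\begin{lemma}\label{semi}
Suppose that $h,h'$ have limits $W,W'$ at scale $\sigma$, possibly for different backgrounds. Then for any fixed tensor $x\neq0$,
$$
w(x)\le\liminf\sigma^{-1}\log|x|_h^2,\qquad d(W,W')\le\liminf\sigma^{-1}d(h,h').
$$
\end{lemma}
\pf We may choose $h^\circ$-orthonormal eigenbases of the $u$ which converge. A coordinate of $x$ which is nonzero in the limit basis is then bounded below. This gives the first inequality. For fixed $r>0$, convexity gives
$$
d(h^\circ e^{ru/\sigma},h'^\circ e^{ru'/\sigma})\le d(h^\circ,h'^\circ)+(r/\sigma)\,d(h,h').
$$
Pass to the limit, divide by $r$, and let $r\to\infty$.\eop

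A nilpotent operator $N$ has a monodromy filtration $L$, characterized by $NL_j\subset L_{j-2}$ and $N^j:\Gr^L_j\cong\Gr^L_{-j}$. Let $\nu(N)^2$ be the sum of the squares of its weights. Suppose $N$ preserves $W$. A {\em relative monodromy filtration} is a filtration $M$ with $NM_c\subset M_{c-2}$ which induces on each $\Gr^W_a$ the monodromy filtration with weights shifted by $a$.

\begin{lemma}\label{rel}
If $NM_c\subset M_{c-2}$ for all $c$, then $d(W,M)\ge\nu(\Gr^WN)$. Equality holds if and only if $M$ is a relative monodromy filtration, and there is at most one such $M$.
\end{lemma}
\pf The number $d(W,M)^2$ is the sum of the corresponding numbers for the $\Gr^W_a$. For the first two assertions we may therefore assume that $W$ has the single weight $0$. Let $m_i,l_i$ be the weights of $M,L$ in a common adapted basis. The isomorphism $N^j:\Gr^L_j\to\Gr^L_{-j}$ lowers $M$ by $2j$. Taking determinants gives $\sum m_il_i\ge\sum l_i^2$, so $\sum m_i^2\ge\nu(N)^2+d(M,L)^2$, as required.

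If $M\ne M'$ were both relative monodromy filtrations, their midpoint would still be lowered by $2$ under $N$. By (\ref{cat}) it would be strictly closer to $W$, which is impossible.\eop

\sect{The weight filtration}

Let $X\to\Delta$ be a family of connected projective curves, smooth for $t\ne0$, with $X_0$ nodal and singular. After rescaling $t$, a neighborhood of each node $e$ is given by $xy=t^{m_e}$ with $|x|,|y|\le1$. We take $t=e^{-2\pi T}$ real; any ray can be put in this position. Then $X_t$ is a union of {\em necks}
$$
[0,T_e]\times\rr/\zz,\qquad T_e=m_eT,\qquad x=e^{-2\pi(s+i\theta)},
$$
and of compact surfaces with boundary $P_v$, one for each component of the normalization of $X_0$. The conformal structure of $P_v$ is that at $t=0$, up to $O(t)$ in the ${\cal C}^\infty$ topology. Each node has two {\em branches} $b,b'$. When we discuss one branch, $s$ is measured from its end of the neck.

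Let $V$ be an irreducible local system on $X_t$. Choose interior points $o_v\in P_v$, and paths from $o_v$ to the points $(0,0)$ of its branches. Using these paths and the lines $\theta=0$, we identify all the stalks along such a line with the stalks $V_v$ at its two ends. Sections over the neck are functions with $\phi(s,\theta+1)=g\phi(s,\theta)$, where $g=g_e$ is the monodromy. Let $N=N_e$ be the logarithm of the unipotent part of $g$, and put $\ell_e^2=\sum(2\log|\lambda|)^2$, summed over the eigenvalues of $g$ with multiplicity.

\subsect{Admissible systems}

An {\em admissible system} $W$ is a collection of filtrations $W_v$ of the $V_v$ by $\pi_1(P_v)$-submodules such that:
\begin{enumerate}
\item every $W_{v,a}/W_{v,a-1}$ is a semisimple $\pi_1(P_v)$-module;
\item for every branch $b$ at $v$, the relative monodromy filtration $M_b$ of $N$ and $W_v$ exists.
\end{enumerate}
We normalize by asking that the weights have sum zero at one chosen vertex $v_0$. Admissible systems exist: take Jordan-H\"older filtrations with widely spaced weights. Condition 1 says that the radical of the image of $\cc[\pi_1(P_v)]$ in $\End V_v$ has weight $\le-1$. It implies that $\Gr^WV_v$ is the semisimplification $V_v^{ss}$. We write $\nu_b$ for the value of $\nu(N)$ on $V_v^{ss}$.

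The two filtrations at a node need not agree, and we measure their discrepancy by
$$
Q(W)=\sum_e\frac1{m_e}\,d(M_b,M_{b'})^2 .
$$
Let $Q_{\min}$ be its infimum.

\subsect{A filtered complex}

Let $E$ be a tensor construction on $V$, for example $V$ or $\End V$. A {\em cochain} $\phi$ consists of a vector $\phi_v\in E_v$ for each $v$, and three vectors $\phi_{e,1},\phi_{e,2},\phi_{e,3}$ in the stalk along each neck. Write $C^0=C_P\oplus C_I$ for the space of cochains, where $C_P=\bigoplus E_v$. A neck from $v$ to $v'$ gives a chain
$$
\phi_v,\ \phi_{e,1},\ \phi_{e,2},\ \phi_{e,3},\ \phi_{v'} .
$$
Its four pairs of consecutive terms are called {\em links} and are written $(\phi_{Z-},\phi_{Z+})$. To the four links $Z$ we attach the filtrations $W_v,M_b,M_{b'},W_{v'}$ and the numbers $\rho_Z=0,1,1,0$.

Let $\gamma$ run through fixed generators of the groups $\pi_1(P_v)$. Define $d\phi$ to be the list of vectors
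$$
\gamma\phi_v-\phi_v,\qquad \phi_{Z+}-\phi_{Z-},\qquad g\phi_{Z\pm}-\phi_{Z\pm}.
$$
It lies in a direct sum $C^1$ of stalks. We filter the summands of the first kind by $W_v$. The other two kinds get the filtration of $Z$, with weights lowered by $\rho_Z$ for the second kind and raised by $\rho_Z$ for the third.

A class $c\in H^1(X_t,E)$ defines a local system $E^c$ of affine spaces under $E$. Its de Rham representatives are the derivatives $D\phi$ of the smooth sections of $E^c$. Our formulas also define $d\phi\in C^1$ for cochains with values in $E^c$, and this presents $H^1(X_t,E)$ as a subquotient of $C^1$. Let $W$ denote the induced filtration. Thus $w(c)$ is the minimum of $w(d\phi)$ over the cochains of $E^c$.

Finally take $E=\End V$. The kernel of $d$ on $C^0$ is the line of scalars, so $d$ is injective on $C_I$. Let $\omega\in\bigwedge^{\dim C_I}C^1$ be the image of a volume element of $C_I$. For $0\le j<\dim C_P$ the linear map
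$$
d_j:{\textstyle\bigwedge^j}C_P\to{\textstyle\bigwedge^{\dim C_I+j}}C^1,\qquad f_1\wedge\cdots\wedge f_j\mapsto\omega\wedge df_1\wedge\cdots\wedge df_j
$$
is nonzero. Let $\Lambda_j(W)$ be its weight, and put $\Lambda=(\Lambda_0,\Lambda_1,\ldots)$.

\medskip
Fix background metrics on the $V_v$. A metric on $V$ is {\em normalized} if its determinant at $o_{v_0}$ is that of the background. Let $h_t$ be the normalized harmonic metric. The {\em Hodge norm} of a class in $H^1(X_t,E)$ is the least $L^2$ norm of a representative, for the metric induced by $h_t$.

\begin{theorem}\label{main}
There is exactly one admissible system $W$ for which $(Q,\Lambda_0,\Lambda_1,\ldots)$ is smallest in the lexicographic order. Its weights are rational. As $t\to0$ the following hold.

{\rm(a)} For each $v$, $d(h_t(o_v),T^{W_v})=o(\log T)$. Along the line $\theta=0$ in a neck, $h_t$ stays within $o(\log T)$ of the broken geodesic through $T^{W_v},T^{M_b},T^{M_{b'}},T^{W_{v'}}$.

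{\rm(b)} For any tensor construction $E$, the Hodge metric of $H^1(X_t,E)$ is at distance $o(\log T)$ from $T^W$.

{\rm(c)} The energy is
$$
\Ee(h_t)=T\sum_em_e\ell_e^2+\Ee_0+\big(Q_{\min}+o(1)\big)\frac{(\log T)^2}T,
$$
where $\Ee_0$ is the renormalized energy of the $V^{ss}_v$, defined in \S4.
\end{theorem}

The proof occupies \S\S4--6. It suffices to prove the estimates along an arbitrary nonprincipal ultrafilter on an arbitrary sequence $T\to\infty$. We fix these, and understand limits and inequalities in that sense. We write
$$
A\preceq B\ \text{ if }A\le T^{o(1)}B,\qquad A\ll B\ \text{ if }A\le T^{-\eta}B\text{ for some }\eta>0,
$$
and $A\approx B$ if $A\preceq B\preceq A$. For functions and hermitian forms these relations are meant uniformly. The letter $C$ denotes constants independent of $T$.

\sect{The energy}

We allow Lipschitz metrics $h$ on a flat bundle. Let $\psi=h^{-1}dh$ in a flat frame, and let $\Ee(h)=\int|\psi|^2$. If the connection is $D=d+A$ in a unitary frame, then $\psi=-(A+A^*)$. So for a flag of flat subbundles, with induced metric $\bar h$ on the associated graded and off-diagonal part $\beta$ of $A$, we have
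\begin{equation}\label{flag}
|\psi(h)|^2=|\psi(\bar h)|^2+2|\beta|^2 .
\end{equation}
Along a path $h_\tau=he^{\tau u}$, each component of $\psi(h_\tau)$ is a Jacobi field, whose derivative is the covariant derivative of $u$. Its norm is therefore convex in $\tau$, and
\begin{equation}\label{convex}
\partial_\tau^2|\psi(h_\tau)|^2\ge2|d\lambda(u)|^2,
\end{equation}
where $\lambda(u)$ is the vector of ordered eigenvalues of $u$.

On a neck write $h(s)=h(s,0)$ and $\ve_h(s)=\int_0^1|\psi|^2d\theta-\ell_e^2$. If $|\psi|\le C$, then
\begin{equation}\label{circle}
\int_0^1|\psi_s|^2d\theta\le\ve_h(s),\qquad |N|^2_{h(s)}\le C\ve_h(s).
\end{equation}
To see this, apply (\ref{flag}) on the circle to a full $g$-invariant flag. It gives $\int|\psi_\theta|^2\ge\ell_e^2+2\int|\beta|^2$. This proves the first inequality, and shows that $g$ is within $C\ve_h(s)^{1/2}$ of a diagonal matrix with the same eigenvalues. Now $N$ is a fixed polynomial in $g$, and that polynomial vanishes on the diagonal matrix.

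Fix a logarithm $B$ of $g$ which is a polynomial in $g$. Let $p(s)$ be a path of metrics making the generalized eigenspaces of $g$ orthogonal. It defines a {\em cylindrical metric} $|x|_{h(s,\theta)}=|e^{-\theta B}x|_{p(s)}$, for which
\begin{equation}\label{cyl}
\ve_h(s)=|p'(s)|^2+2|N|^2_{p(s)} .
\end{equation}

\subsect{The tame harmonic metrics}

Attach half-infinite cylinders to $P_v$, with its conformal structure at $t=0$. We use the following case of Simpson's existence theorem and norm estimates \cite[\S\S5--7]{Noncompact}, namely that of trivial filtrations at the punctures; see also \cite{Mochizuki}.

\medskip\noindent{\em An irreducible local system on this surface has a harmonic metric $k$ which on each end is at bounded distance from a standard metric $k'$.}

\medskip\noindent Here $k'$ is a sum of symmetric powers of the tautological weight one variation of Hodge structure, twisted by rank one factors. It is harmonic and cylindrical, with $p(s)=(1+s)^L$ for the monodromy filtration $L$ and a suitable background. We fix $k$ for each constituent of $V_v^{ss}$ and take direct sums. Then $|\psi_s(k')|=\nu_b/(1+s)$, and $|\psi_\theta(k')|\to\ell_e$.

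\begin{lemma}\label{tame}
The form $\psi(k)$ is bounded, $\int_R^\infty\ve_k\,ds=O(1/R)$, and for $s\le s'$
$$
\int_s^{s'}\!\!\int_0^1|\psi_s(k)|\le\nu_b\log\frac{1+s'}{1+s}+C\sqrt{\log(1+s')}.
$$
\end{lemma}
\pf Put $f=(|\psi_s(k)|-|\psi_s(k')|)^2+(|\psi_\theta(k)|-|\psi_\theta(k')|)^2$. Both metrics are harmonic, so the Laplacian of $d(k,k')^2$ is at least $2f$. The average of $d(k,k')^2$ over circles is thus bounded and convex, whence $\iint(1+s)f<\infty$. The last assertion follows by Cauchy-Schwarz.

The Hopf differential is holomorphic, so $\int(|\psi_\theta(k)|^2-|\psi_s(k)|^2)d\theta$ is independent of $s$. Comparison with $k'$ shows that its value is $\ell_e^2$. Hence $\ve_k=2\int|\psi_s(k)|^2d\theta$, which gives the second assertion. The first follows because a harmonic map with locally bounded energy into a nonpositively curved space has bounded gradient.\eop

Define
$$
\Ee_0=\sum_v\int_{P_v}|\psi(k)|^2+\sum_b\int_0^\infty\ve_k\,ds,\qquad \Ex(h)=\Ee(h)-\sum_eT_e\ell_e^2-\Ee_0 .
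$$
When $\psi$ is bounded, the variation of the conformal structure of $P_v$ changes $\Ee(h)$ by $O(t)$, which is absorbed in the error terms below. By the lemma we can choose $R$ between $T/\sqrt{\log T}$ and twice that number, with $\ve_k(R)\le C/R^2$ on all ends. Let $P_v(R)$ be the union of $P_v$ with the parts $s\le R$ of its branches.

\subsect{Test metrics}

\begin{proposition}\label{test}
For each admissible system $W$ there are normalized metrics $h^W$, with $\psi$ bounded, such that
$$
\Ex(h^W)=\big(Q(W)+o(1)\big)(\log T)^2/T .
$$
They satisfy $h^W(o_v)\approx T^{W_v}$, and $h^W(R)\approx T^{M_b}$ on each branch $b$.
\end{proposition}
\pf We work first at one vertex. By condition 1 we can choose equivariant sections $\Gr_a^W\to W_a/W_{a-1}$. Call a splitting $\xi:\Gr^WV\to V$ {\em good} if it lifts these sections.

On a branch, $M_b$ induces the relative monodromy filtration of $W_a/W_{a-1}$. By uniqueness in Lemma \ref{rel}, our sections respect $M_b$. For the same reason $M_b$ is preserved by the semisimple part $g^{ss}$ of $g$. Choose bases of the $\Gr^W_a$ which are adapted to $M_b$ and consist of eigenvectors of $g^{ss}$. They lift, through the sections, to eigenvectors $x_i\in V$ with the same $M_b$-weights. This defines a good splitting $\xi$. The basis $x_i$ is adapted to $W$ and to $M_b$, with weights $a_i$ and $c_i$ say.

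Extend $\xi$ over the end as $e^{\theta B}\xi e^{-\theta\,\Gr B}$. Good splittings form an affine space, so we can extend it further to a smooth good splitting over $P_v$. Using $\xi$ put
$$
h^1=\bigoplus_aT^a\,k|_{\Gr^W_a}.
$$
The off-diagonal part $\beta$ of the connection lowers $W$ by at least one, so $|\beta|^2\le C/T$ on $P_v$. On the end, $h^1$ is at bounded distance from the cylindrical metric $h^2$ for which the $x_i$ are orthogonal and $|x_i|^2=T^{a_i}(1+s)^{c_i-a_i}$. There $\beta$ is given by $(N\xi-\xi\,\Gr N)d\theta$. A nonzero entry from $x_i$ to $x_j$ has $r=a_i-a_j\ge1$ and $c_j\le c_i-2$. For $1+s\le T$ its squared norm is at most
$$
CT^{-r}(1+s)^{r-2}\le C\,T^{-1}(1+s)^{-1}.
$$
By (\ref{flag}), the energies of $h^1$ and $k$ on $P_v(2R)$ differ by $O(\log T/T)$. Also $|N|^2$ and $\ve_{h^2}$ are $O((1+s)^{-2})$ for $h^2$ in this range.

Let $h^W=h^1$ on $P_v(R)$. For $R\le s\le2R$, take the point with parameter $(s-R)/R$ on the geodesic from $h^1$ to $h^2$. By convexity $\ve_{h^W}\le C(\ve_{h^1}+\ve_{h^2}+R^{-2})$ there, and the integral of this is $O(\log T/T)$.

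On the rest of the neck use the cylindrical metric whose path $p$ is the geodesic between the two values $h^2(2R)$. These are within $O(\log\log T)$ of $T^{M_b}$ and $T^{M_{b'}}$. By convexity $|N|^2\le C/R^2$ along $p$. So by (\ref{cyl}) the integral of $\ve$ over this part is
$$
\big(m_e^{-1}d(M_b,M_{b'})^2+o(1)\big)(\log T)^2/T+O(\log T/T).
$$
Add up these contributions, and normalize $h^W$ by a bounded scalar.\eop

In particular $\Ex(h_t)\le C(\log T)^2/T$. Since $\ve\ge0$, the energy of $h_t$ on each $P_v$ and each unit cylinder is bounded. Hence $\psi(h_t)$ is bounded.

\subsect{The lower bound}

A sequence of normalized metrics with $\psi$ bounded is called {\em minimizing} if
$$
\Ex(h)\le\big(Q_{\min}+o(1)\big)(\log T)^2/T .
$$
By Proposition \ref{test} the harmonic metrics form a minimizing sequence.

\begin{proposition}\label{lower}
Let $h$ be a minimizing sequence.

{\rm(a)} At scale $\log T$, the $h(o_v)$ have limits $W_v$ which form an admissible system with $Q(W)=Q_{\min}$. On each branch $h(R)$ has limit $M_b$, and $|N|_{h(R)}\preceq1/T$. Equality holds in the above bound for $\Ex(h)$.

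{\rm(b)} Up to distance $o(\log T)$, the path $h(s)$ is the geodesic between its endpoints on each of $[0,R]$ and $[R,T_e-R]$. The affine parameter is $\log(1+s)$ on the first interval and $s$ on the second.
\end{proposition}
\pf Let $\sigma$ be $\log T$ plus the greatest distance from $h$ to the backgrounds, at the points $o_v$ and along the lines $\theta=0$. Choose a Jordan-H\"older flag on each $P_v$, and write $\bar h=ke^u$ on $P_v(R)$. Then $|u|\le C\sigma$.

A nonnegative convex function $f$ satisfies $f(1)^2\ge f(0)^2+(f^2)'(0)+(f(1)-f(0))^2$. Apply this to the norms of the components of $\psi(ke^{\tau u})$ and integrate. As $k$ is harmonic, the first variation is the boundary term $2\int_{s=R}\langle\psi_s(k),u\rangle d\theta$, which is $O(\sigma/R)$ by the choice of $R$. Together with (\ref{flag}) this gives $\Sigma\le\Ex(h)+O(\sigma/R)$, where
$$
\Sigma=\sum_v2\!\int_{P_v(R)}\!|\beta|^2+\sum_b\int_0^R\!\!\int_0^1\big(|\psi_s(\bar h)|-|\psi_s(k)|\big)^2+\sum_e\int_R^{T_e-R}\!\ve_h .
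$$
All terms of $\Sigma$ are nonnegative. Since $\psi$ is bounded, averaging over $\theta$ shows that $d(h(s),h(s'))\le C+\int_s^{s'}\!\int|\psi_s|$. By Lemma \ref{tame} and Cauchy-Schwarz we get
\begin{align}
d(h(s),h(s'))&\le\nu_b\log\frac{1+s'}{1+s}+C\sqrt{\log T}+C\sqrt{R\Sigma}&&(s\le s'\le R),\label{half}\\
d(h(s),h(s'))&\le C+\Big((s'-s)\int_s^{s'}\!\!\int_0^1|\psi_s|^2\Big)^{1/2}&&(R\le s\le s'\le T_e-R).\label{mid}
\end{align}

Suppose that $\sigma/\log T\to\infty$. Then $\Sigma=o(\sigma^2/T)$, so $h$ varies by $o(\sigma)$ along each line. Each element of $\pi_1(P_v)$ has bounded norm for $h(o_v)$. By Lemma \ref{semi} the limits of the $h(o_v)$ at scale $\sigma$ are invariant and agree across the necks. They define a filtration of the irreducible local system $V$, which by normalization has the single weight zero. This contradicts the definition of $\sigma$.

Thus $\sigma=O(\log T)$ and $\Sigma\le(Q_{\min}+o(1))(\log T)^2/T$. Let $W_v$ and $M_b$ be the limits of $h(o_v)$ and $h(R)$ at scale $\log T$. As before, $W_v$ is invariant.

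We check condition 1. Take a bouquet of loops generating $\pi_1(P_v)$, and move it by small flows of finitely many vector fields spanning the tangent bundle. By Fubini there is a position in which the integral of $|\beta|^2$ along the bouquet is at most $C\Sigma$. The holonomies of $D$ and of its block-diagonal part then differ by $O(\Sigma^{1/2})$. An element $x$ of the radical acts by zero on $V_v^{ss}$, so $|x|^2_{h(o_v)}\le C\Sigma\preceq1/T$. By Lemma \ref{semi} it has weight $\le-1$.

Next, some $s\in[R,2R]$ has $\ve_h(s)\le\Sigma/R\preceq T^{-2}$, and $h(s)\approx h(R)$ by (\ref{mid}). By (\ref{circle}) we get $|N|_{h(R)}\preceq1/T$, so $N$ lowers $M_b$ by $2$. On the other hand (\ref{half}) and Lemma \ref{semi} give $d(W_v,M_b)\le\nu_b$. By Lemma \ref{rel} this is an equality and $M_b$ is the relative monodromy filtration. So $W$ is admissible.

Put $D_e=d(h(R),h(T_e-R))$. By Lemma \ref{semi} and (\ref{mid}),
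\begin{equation}\label{chain}
Q(W)\le\lim\sum_e\frac{D_e^2}{m_e(\log T)^2}\le\lim\frac T{(\log T)^2}\sum_e\int_R^{T_e-R}\!\!\!\int_0^1|\psi_s|^2\le\lim\frac{T\,\Sigma}{(\log T)^2}\le Q_{\min}.
\end{equation}
Hence these are all equalities, neck by neck. This proves (a).

For (b), consider one of the two intervals. Let $\tau\in[0,1]$ be the normalized parameter of $s$, let $D',D''$ be the distances from $h(s)$ to the values of $h$ at the two ends, and let $D$ be the distance between those values. We have
$$
(1-\tau)D'^2+\tau D''^2\le\tau(1-\tau)D^2+o((\log T)^2).
$$
On the first interval this follows from (\ref{half}) and $d(W_v,M_b)=\nu_b$. On the second it follows from (\ref{mid}) and equality in (\ref{chain}). Now apply (\ref{cat}).\eop

This proves part (c) of Theorem \ref{main}.

\sect{Hodge norms and cochains}

Let $h$ be a minimizing sequence. To the four links of a neck attach the metrics $h_Z=h(o_v),\,h(R),\,h(T_e-R),\,h(o_{v'})$ and the numbers $r_Z=T^{\rho_Z}$. Give $C^1$ the metric for which $|d\phi|^2$ is
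$$
b_h(\phi)=\sum_{v,\gamma}|\gamma\phi_v-\phi_v|^2_{h(o_v)}+\sum_Z\Big(r_Z^{-1}|\phi_{Z+}-\phi_{Z-}|^2_{h_Z}+r_Z\sum_\pm|g\phi_{Z\pm}-\phi_{Z\pm}|^2_{h_Z}\Big).
$$
Its limit at scale $\log T$ is the filtration of \S3. Fix a small disc $B_v$ around $o_v$. For a section $y$, let $\bar y=(\bar y_v)$ be the collection of its means over these discs.

\begin{lemma}\label{model}
Let $E$ be a tensor construction and $c\in H^1(X_t,E)$. The following estimates are uniform in $c$, $\phi$ and $y$.

{\rm(a)} There is an affine map $\iota$ from cochains to Lipschitz sections of $E^c$, independent of $h$, with
$$
\|D\iota\phi\|^2_{L^2}+\sup|D\iota\phi|^2\preceq b_h(\phi).
$$
The section $\iota\phi$ equals $\phi_v$ on $B_v$, and takes each value $\phi_{Z\pm}$ at a point where $h\approx h_Z$ for every minimizing sequence $h$.

{\rm(b)} For any Lipschitz section $y$ of $E^c$ there is a cochain with $\phi_v=\bar y_v$ and $b_h(\phi)\preceq\|Dy\|^2_{L^2}$.
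\end{lemma}
\pf Identify the four links with the intervals
$$
[0,1],\qquad[R,2R],\qquad[T_e-2R,T_e-R],\qquad[T_e-1,T_e].
$$
The interval $Z$ has length $\approx r_Z$, and $h\approx h_Z$ on it. Put $r(s)=1+\min(s,T_e-s)$, so that $\int ds/r\preceq1$. By Proposition \ref{lower}(b), between two consecutive links $h$ follows the geodesic from $h_Z$ to $h_{Z'}$ and $\log r$ is affine in the same parameter, both up to $o(\log T)$. Since $\psi$ is bounded, any fixed polynomial in $g$ has bounded norm.

(a) Let $f(s)$ be equal to $\phi_{e,1},\phi_{e,2},\phi_{e,3}$ on the three gaps between the links, and let it pass linearly from $\phi_{Z-}$ to $\phi_{Z+}$ on each link. Put $\iota\phi=(1-\theta)f+\theta gf$ for $0\le\theta\le1$. Extend it over $P_v$ as a convex combination of translates of $\phi_v$, using a fixed equivariant partition of unity on the universal cover. The estimates on $P_v$ and on the links are immediate. On a gap $f$ is constant, and by convexity $r|gf-f|^2$ is $\preceq$ the larger of its two end values. These are $\preceq b_h(\phi)$.

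(b) Put $\epsilon=\|Dy\|^2_{L^2}$ and $f(s)=\int_0^1y(s,\theta)d\theta$. The Poincar\'e and trace inequalities give
$$
|\gamma\bar y_v-\bar y_v|^2+|f(0)-\bar y_v|^2+\int\big(|f'|^2+|gf-f|^2\big)ds\le C\epsilon .
$$
In each link choose a point where the value $f_Z$ of $f$ satisfies $r_Z|gf_Z-f_Z|^2\preceq\epsilon$. For consecutive links $Z,Z'$ it is enough to find a point $x$ of the stalk with
$$
r_Z^{-1}|x-f_Z|^2_{h_Z}+r_Z|gx-x|^2_{h_Z}\preceq\epsilon,
$$
and with the same estimate for $Z'$.

Take a basis $x_j$ orthogonal for $h_Z$ and $h_{Z'}$. Between the links, $r(s)/|x_j|^2_{h(s)}$ is $\preceq$ the larger of its two end values. By Cauchy-Schwarz, the squared modulus of the $j$-th coordinate of $f_{Z'}-f_Z=\int f'$ is $\preceq\epsilon$ times that value. Assigning each coordinate to the corresponding end, we obtain
$$
f_{Z'}-f_Z=z+z',\qquad|z|^2_{h_Z}\preceq r_Z\epsilon,\qquad|z'|^2_{h_{Z'}}\preceq r_{Z'}\epsilon .
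$$
The affine stalk is a product of two factors, with bounded projections: the linear part of $g$ is unipotent on the first, and does not have the eigenvalue $1$ on the second. In the first factor take $x=f_Z+z=f_{Z'}-z'$. This works because there $|g-1|\le C|N|\preceq1/r_Z$ for $h_Z$, and likewise for $Z'$. In the second factor let $x$ be the fixed point of $g$. This works because there $(g-1)^{-1}$ is bounded.\eop

\sect{The second minimization}

In this section $E=\End V$ until the final proof. We will use the harmonic equation in the following form.

\begin{lemma}\label{harm}
Let $h=h_t$ be harmonic.

{\rm(a)} Let $F\subset V$ be a Lipschitz subbundle with orthogonal projector $\pi$, and let $\beta_F$ be the $\Hom(F,V/F)$-valued form induced by $D$. Then $\|D\pi\|^2_{L^2}=2\|\beta_F\|^2_{L^2}$.

{\rm(b)} The $L^2$ norm of a Lipschitz section $y$ of $E$ over any unit disc is at most $C\big(\|y\|_{L^2(B_{v_0})}+T^{1/2}\|Dy\|_{L^2}\big)$.
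\end{lemma}
\pf Write $D=\nabla-\psi/2$ with $\nabla$ unitary. Harmonicity means $\nabla^*\psi=0$. Let $\beta_F$ and $\beta'$ be the two off-diagonal blocks of $D$ for $F\oplus F^\perp$. Then $|D\pi|^2=|\beta_F|^2+|\beta'|^2$, while
$$
0=\int\langle\psi,\nabla\pi\rangle=\int\big(|\beta'|^2-|\beta_F|^2\big).
$$
This is (a). For (b), the cross term in $\|Dy\|^2$ integrates to zero, so the function $|y|$ has Dirichlet integral at most $\|Dy\|^2$. Now use the Poincar\'e inequality on the $P_v$ and on unit cylinders, and Cauchy-Schwarz along the necks.\eop

For a minimizing sequence $h$, give $C_P$ the metric $n_h=\bigoplus h(o_v)$ and put
$$
\Lambda_j(h)=\lim\frac{\log|d_j|^2_h}{\log T}.
$$
Let $q_h(f)$, for $f\in C_P$, be the minimum of $b_h$ on $f+C_I$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $q_h$ relative to $n_h$. Only the last one is zero. The others lie between $T^{-C}$ and $T^C$, because all our metrics are within $O(\log T)$ of fixed ones. The number $|d_0|^2$ is the Gram determinant of $b_h$ on $C_I$, and
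\begin{equation}\label{prod}
|d_j|^2\approx|d_0|^2\lambda_1\cdots\lambda_j .
\end{equation}

\begin{proposition}\label{second}
Let $h$ be the sequence of harmonic metrics and let $h'$ be any minimizing sequence. Then either $h'\approx h$ on $X_t$, or $\Lambda(h)<\Lambda(h')$ in the lexicographic order.
\end{proposition}
\pf Write $h'=he^u$ and $h_\tau=he^{\tau u}$, and use the subscript $\tau$ for objects attached to $h_\tau$. By convexity every $h_\tau$ with $0\le\tau\le1$ is minimizing.

\medskip{\em Step 1: $u$ defines an almost flat grading.} Put $\Theta=|\psi_0|^2+|\psi_1|^2-2|\psi_{1/2}|^2$. This function is bounded, and
$$
\int\Theta\le\Ee(h')-\Ee(h)=o\big((\log T)^2/T\big).
$$
The function $\lambda(u)$ has bounded gradient, and $|d\lambda(u)|^2\le2\Theta$ by (\ref{convex}). So its oscillation is $o(\log T)$. The eigenvalues of $u/\log T$ therefore converge uniformly to constants $a_1<\cdots<a_p$. Assume that $h'\approx h$ fails. By normalization $p\ge2$. Let $\kappa$ be the least of the gaps $a_{i+1}-a_i$, let $V=\bigoplus V_i$ be the corresponding spectral decomposition of $u$, and let $U$ act by $a_i$ on $V_i$.

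The $V_i$ are orthogonal for all $h_\tau$. Let $\beta_{ij}:V_j\to V_i$ be the off-diagonal blocks of $D$, so that $|\beta_{ij}|^2_\tau\approx T^{\tau(a_i-a_j)}|\beta_{ij}|^2_0$. Expand $|\psi_\tau|^2=|A+A^*|^2$ in blocks. The diagonal blocks give a convex function of $\tau$, the cross terms ${\rm Tr}(\beta_{ij}\beta_{ji})$ are constant, and the rest is $2\sum|\beta_{ij}|^2_\tau$. Taking second differences, we find
$$
|\beta_{ij}|^2_0+|\beta_{ij}|^2_1\le\Theta .
$$
Hence $|DU|_0$ is bounded, and $\|\beta_{ij}\|_0^2\preceq T^{-1-\kappa}$ for $i>j$. Applying Lemma \ref{harm}(a) to the subbundles $V_1\oplus\cdots\oplus V_i$ gives
$$
\|DU\|^2_0\preceq T^{-1-\kappa}.
$$

We regard $n_\tau$ as a form on $C^0$ which vanishes on $C_I$. Lemmas \ref{harm}(b) and \ref{model}(a) have two consequences. First, for every cochain,
\begin{equation}\label{sup}
\sup|\iota\phi|^2_0\preceq n_0(\phi)+T\,b_0(\phi).
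\end{equation}
Second, for each $\eta>0$ there is $\eta'>0$ such that
\begin{equation}\label{close}
n_0(Y-\bar U)\le T^{-\eta}\ \text{ and }\ b_0(Y)\le T^{-1-\eta}\quad\Longrightarrow\quad\sup|\iota Y-U|_0\le T^{-\eta'}.
\end{equation}
Indeed $\iota Y-U$ has bounded derivative, and its $L^2$ norm on each unit disc is at most a fixed negative power of $T$.

\medskip{\em Step 2: the flattest approximation to $U$.} Decompose $\bar U$ into orthogonal eigenvectors of $q_0$, and discard the components of norm $\ll1$. Let $f$ be the remaining sum and $\lambda$ the largest eigenvalue occurring in it. We have $\lambda\ne0$, since $U$ stays away from the scalars. By construction,
\begin{equation}\label{best}
n_0(f'-\bar U)\ll1\quad\Longrightarrow\quad\lambda\preceq q_0(f').
\end{equation}
Taking $f'=\bar U$ and using Lemma \ref{model}(b), we get $\lambda\preceq T^{-1-\kappa}$. Let $m\ge0$ be the number of eigenvalues of $q_0$ which are $\gg\lambda$, so that $\lambda_{m+1}\approx\lambda$. Choose $\eta>0$ with
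$$
n_0(f-\bar U)\le T^{-2\eta},\qquad\lambda\le T^{-1-2\eta},\qquad\lambda_j\ge T^{2\eta}\lambda\quad(j\le m).
$$
Extend $f$ to a cochain $Y$ with $b_0(Y)\preceq\lambda$. It satisfies (\ref{close}). From now on $\delta>0$ is a fixed number, sufficiently small compared with $\eta$ and $\eta'$. The constants $C$ do not depend on $\delta$. Norms for $h_0$ and $h_\delta$ differ by at most a factor $T^{C\delta}$.

\medskip{\em Step 3: $\Lambda_j(h_\delta)=\Lambda_j(h_0)$ for $j\le m$.} The space $C^0$ is an algebra. Put $G=\exp(\frac\delta2(\log T)Y)\in C^0$. By (\ref{close}) each value of $G$ is within $T^{C\delta-\eta'}$ of $T^{\delta U/2}$ at the corresponding point. So it carries $h_\delta$ to $h_0$ there, up to a factor $T^{o(1)}$.

Each component of $d\phi$ has the form $\phi'-\phi''$, where $\phi''$ is a value of $\phi$, and $\phi'$ is a value or a conjugate of a value by some $\gamma$ or $g$. The same component of $d(G\phi G^{-1})$ is
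$$
G''(\phi'-\phi'')G''^{-1}+\big(G'\phi'G'^{-1}-G''\phi'G''^{-1}\big).
$$
For $h_0$, the first terms have total squared norm $\approx b_\delta(\phi)$. We have $|G'-G''|\le T^{C\delta}|Y'-Y''|$. So by (\ref{sup}) the second terms have total squared norm at most
$$
T^{C\delta}\lambda\big(n_\delta(\phi)+Tb_\delta(\phi)\big)\ll b_\delta(\phi)+\mu\,n_\delta(\phi),\qquad\mu:=T^\eta\lambda .
$$
It follows that
$$
(b_0+\mu n_0)\circ{\rm Ad}\,G\approx b_\delta+\mu n_\delta,\qquad n_0\circ{\rm Ad}\,G\approx n_\delta .
$$
Now ${\rm Ad}\,G$ preserves $C_P$ and $C_I$, and has determinant one on $C_I$. Restricting to $C_I$ shows that $\Lambda_0(h_\delta)=\Lambda_0(h_0)$. Minimizing over $C_I$ shows that $\lambda_j(h_\delta)+\mu\approx\lambda_j(h_0)+\mu$ for all $j$, so $\lambda_j(h_\delta)\approx\lambda_j(h_0)$ for $j\le m$. The claim follows from (\ref{prod}).

\medskip{\em Step 4: $\Lambda_{m+1}(h_\delta)>\Lambda_{m+1}(h_0)$.} Suppose not, so that $\lambda_{m+1}(h_\delta)\preceq\lambda$. Since $q_\delta(f)\le T^{C\delta}\lambda$, the components of $f$ along the first $m$ eigenvectors of $q_\delta$ have squared norm at most $T^{C\delta-2\eta}$. Remove them and extend the result to a cochain $Y^\sharp$ with $b_\delta(Y^\sharp)\preceq\lambda$. This cochain satisfies the hypotheses of (\ref{close}). Thus $y=\iota Y^\sharp$ is within $T^{-\eta'}$ of $U$, and $\|Dy\|^2_\delta\preceq\lambda$ by Lemma \ref{model}(a) for $h_\delta$.

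For $i<p$ let $F_i$ be the sum of the generalized eigenspaces of $y$ with eigenvalues near $a_1,\ldots,a_i$. The resolvent formula for the spectral projector shows that $F_i$ is within $CT^{-\eta'}$ of $V_1\oplus\cdots\oplus V_i$, and that $|\beta_{F_i}|_\delta\le C|Dy|_\delta$. As $\delta$ is small compared with $\eta'$, we have $h_\delta\preceq T^{\delta a_i}h_0$ on $F_i$ and $T^{\delta a_{i+1}}h_0\preceq h_\delta$ on $V/F_i$. Therefore
$$
\|\beta_{F_i}\|^2_0\preceq T^{-\delta\kappa}\lambda .
$$
Let $\pi_i$ be the $h_0$-orthogonal projector onto $F_i$, and put $z=a_p-\sum(a_{i+1}-a_i)\pi_i$. Then $\sup|z-U|_0\ll1$. Lemmas \ref{model}(b) and \ref{harm}(a) give $q_0(\bar z)\preceq\|Dz\|_0^2\ll\lambda$. This contradicts (\ref{best}).

\medskip Finally, each $\Lambda_j(h_\tau)$ is convex in $\tau$, because $d_j$ is a fixed tensor. Steps 3 and 4 then give $\Lambda_j(h')\ge\Lambda_j(h)$ for $j\le m$, and $\Lambda_{m+1}(h')>\Lambda_{m+1}(h)$.\eop

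\noindent{\em Proof of Theorem \ref{main}:} Let $W$ be the limit of the harmonic metrics $h$, given by Proposition \ref{lower}. It minimizes $Q$, so $h^W$ is a minimizing sequence. Lemma \ref{semi}, applied to $d_j$, gives
$$
\Lambda_j(h^W)=\Lambda_j(W)\le\Lambda_j(h)\qquad\text{for all }j.
$$
By Proposition \ref{second} we must have $h\approx h^W$. If $W'\ne W$ also minimizes $Q$, the same proposition applied to $h^{W'}$ gives $\Lambda(W)<\Lambda(W')$. So $W$ is the unique lexicographic minimum. In particular it does not depend on the sequence or the ultrafilter.

Part (a) now follows from Propositions \ref{test} and \ref{lower}(b). By Lemma \ref{model} the squared Hodge norm of a class $c$ is $\approx$ the minimum of $b_h$ over the cochains of $E^c$. By (a), the metric of $C^1$ is $\approx T^W$ for the filtration of \S3. Passing to the subquotient $H^1(X_t,E)$ gives (b). Part (c) was proved in \S4.

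It remains to prove rationality. Let $\alpha:\rr\to\qq$ be any $\qq$-linear map with $\alpha(1)=0$. Replace every weight $a$ of the $W_v$ and $M_b$ by $a+\epsilon\alpha(a)$. This preserves all rational affine relations among the weights, and for small $|\epsilon|$ it preserves any finite set of strict inequalities. So we get admissible systems $W^\epsilon$.

Write $Q(W)=\sum r_ix_i^2$, with the $r_i$ positive and rational and the $x_i$ differences of weights. Minimality gives $\sum r_i\alpha(x_i)x_i=0$. Applying $\alpha$ to this equation gives $\sum r_i\alpha(x_i)^2=0$, so $Q(W^\epsilon)$ is constant. Each $\Lambda_j(W^\epsilon)$ is affine in $\epsilon$ near zero, so lexicographic minimality forces them to be constant too. By uniqueness $W^\epsilon=W$. Thus every such $\alpha$ kills the weights, which are therefore rational.\eop

\sect{The quaternionic structure and the Noether-Lefschetz locus}

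We now allow fibers of any dimension. At a smooth point $V$ of $M_B$, the Hodge metric of $H^1(X_t,\End V)$ is the hyperk\"ahler metric. Together with the holomorphic symplectic form, which does not depend on $t$, it determines the quaternionic structure.

\begin{theorem}
Let $X\to\Delta$ be a projective morphism, smooth with connected fibers over the punctured disc, and give the fibers K\"ahler metrics in the class of a relative polarization. Let $V$ be an irreducible local system on $X_t$. Then $H^1(X_t,\End V)$ has a unique filtration $W$ such that the Hodge metric is at distance $o(\log T)$ from $T^W$ as $t\to0$ along a ray. Its weights are rational.
\end{theorem}
\pf Cut $X$ by general hyperplanes to obtain a family of curves $C_t$, smooth for small $t\ne0$. By the Lefschetz theorem $V|_{C_t}$ is irreducible and the restriction map on $H^1$ is injective.

The harmonic metric is pluriharmonic, so it restricts to a harmonic metric. By the K\"ahler identities \cite[\S2]{Higgs}, a harmonic one-form $\alpha$ has a closed conjugate $\alpha^\dagger$, obtained by taking the adjoint and applying the complex structure of $X_t$. This remains true on $C_t$, so $\alpha|_{C_t}$ is harmonic. Up to a constant, $\|\alpha\|^2$ is the pairing of the closed form ${\rm Tr}(\alpha\wedge\alpha^\dagger)$ with a power of the polarization, hence with the class of $C_t$. So restriction is an isometry up to a factor independent of $t$.

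After a finite base change, which multiplies $T$ by a constant, the family $C_t$ has a nodal or smooth limit. In the first case restrict the filtration of Theorem \ref{main}(b). In the second the metric converges and all weights are zero. Uniqueness holds because $w(c)=\lim\log\|c\|_t^2/\log T$.\eop

We return to curves. Suppose $V$ comes from a variation of Hodge structure on $X-X_0$. The theorem of Cattani and Kaplan \cite{CK} then implies that the relative monodromy filtrations from the two sides of a node agree. Our filtrations have this property as soon as $V$ is a variation of Hodge structure on a sequence of fibers. This is a topological condition for the nonabelian Noether-Lefschetz locus of $V$ to approach $X_0$ along a ray. No integral structure is needed.

\begin{corollary}
Suppose that $V$ underlies a polarized complex variation of Hodge structure on $X_t$ for a sequence of positive $t\to0$. Then $\ell_e=0$ and $M_b=M_{b'}$ at every node. In particular $Q_{\min}=0$.
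\end{corollary}
\pf For the harmonic metric, $\int(|\psi_s|^2-|\psi_\theta|^2)d\theta$ is constant along a neck. Average it over $[R,T_e-R]$. By the equalities in (\ref{chain}), its value is
$$
-\ell_e^2+\big(m_e^{-2}d(M_b,M_{b'})^2+o(1)\big)(\log T/T)^2 .
$$
For a variation of Hodge structure the Higgs field is nilpotent, so the Hopf differential vanishes and this value is zero.\eop

\subsect{Examples}

{\em Fractional weights.} Let $X_0$ consist of two curves $C_1,C_2$ of genus at least two meeting in one node, with $m_e=1$. Let $V$ be pulled back from $X_0$, irreducible on $C_2$, and equal to $K\oplus S''$ on $C_1$. Here
$$
0\to S\to K\to S'\to0
$$
is a nonsplit extension of irreducibles, $S$ has rank $p$, $S'$ has rank $q$, and $S''$ has rank one and is isomorphic to neither. Normalize so that the weight on $C_2$ is zero. Then $Q$ is the sum of the squares of the weights on $C_1$, and the weight of $S'$ must exceed that of $S$ by at least one. The minimum is $Q_{\min}=pq/(p+q)$. It is attained at the filtration $S\subset S\oplus S''\subset V$ with weights
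$$
a=-\frac q{p+q},\qquad0,\qquad\frac p{p+q}.
$$
Represent a nonzero class in $H^1(C_1,\Hom(S'',S))$ by a form supported inside $P_1$, and extend it by zero. This gives a tangent vector $c$ with $w(c)\le a$. Its image in $H^1(P_1,\Hom(S'',K))$ is nonzero, and all weights of $\Hom(S'',K)$ are at least $a$. So $w(c)=a$. Every rational number in $(-1,0)$ is therefore a growth exponent of Hitchin's metric. Since the exponents of a classical nilpotent orbit are integers, this metric is not in general comparable to the metric of such an orbit.

\medskip{\em The second minimization is needed.} Take again two components and one node. On each side let $V$ be a sum of two nonisomorphic irreducibles of rank two, with nontrivial unipotent monodromy at the node. Write the stalk as $\cc^2\otimes\cc^2$ with $N=N_0\otimes1$. Glue the two sides by $1+N_0\otimes A$, where both off-diagonal entries of $A$ are nonzero. Then $V$ is irreducible. Give the two summands the weights $\epsilon$ and $-\epsilon$ on both sides. For all $|\epsilon|\le1$ the gluing map preserves the relative monodromy filtration, so $Q=0$ on this whole segment.

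\sect{An open problem: the terms of lower order}

Theorem \ref{main} determines the exponents, whereas Schmid's estimates hold up to a bounded factor. In the first example above, the energy is roughly a function $e^{-x}+x^2/T$ of the logarithmic ratio $x$ of the metrics on $S'$ and $S$. Its minimum is near $x=\log T-\log\log T$. This heuristic and the results of \cite{HKKP} suggest the following.

\medskip\noindent{\bf Question:} Is the squared Hodge norm of a fixed class equal, up to a bounded factor, to a finite product $T^{w_0}(\log T)^{w_1}(\log\log T)^{w_2}\cdots$ with rational exponents?

\medskip Our estimates are also for one local system at a time. The weights jump when $V$ becomes reducible on a component, so a uniform statement would have to describe the passage between these strata. The nonabelian Clemens-Schmid sequence and the complete expansions asked for in \cite[\S13]{Simpson} are not addressed here.

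\end{document}
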